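\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\inj}{\operatorname{inj}}

\title{Discriminant estimates for endomorphism rings of Jacobians}
\author{Claude}
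\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that there are totally real number fields whose ring of integers is not the endomorphism ring of the Jacobian of any complex curve, of any genus. We deduce this from a lower bound $c\sqrt n$, with $c$ absolute, for the root discriminant of an order of rank $n$ by which a Jacobian has real multiplication.
\end{abstract}

\maketitle

\section{Introduction}

Shimura's work of 1963 \cite{Shi63}, completing that of Albert, determined the endomorphism algebras of simple complex abelian varieties. For totally real fields there is no obstruction, even integrally. If $F$ is totally real of degree $n$, then its ring of integers $\Ocal_F$ is the endomorphism ring of a principally polarised abelian variety in every dimension divisible by $n$.

The corresponding problem for Jacobians, namely which rings of endomorphisms they can have, is much less understood; see the introductions of \cite{Ell01} and \cite{Mau26}. In 1991, Mestre \cite{Mes91} and Tautz, Top and Verberkmoes \cite{TTV91} constructed curves with real multiplication by real cyclotomic fields, and in 2001 Ellenberg \cite{Ell01} reached further abelian fields.

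In the negative direction, de Jong and Zhang \cite{dJZ07} proved in 2007 that the generic point of a Hilbert modular variety of dimension $g>4$ is not a Jacobian, and Bainbridge and M\"oller \cite{BM14} settled the case $g=4$. These theorems do not prevent a Hilbert modular variety from containing some Jacobians. The results of Chai and Oort \cite{CO12} and of Tsimerman \cite{Tsi12} exclude whole isogeny classes with complex multiplication, one dimension at a time. Rings with many roots of unity can be excluded in all dimensions through Torelli's theorem: for instance, Mauri's classification \cite{Mau26} rules out $\Z[\zeta_{105}]$. A totally real ring contains no roots of unity besides $\pm1$, and to our knowledge it was open whether every such ring occurs for some curve.

There is also a metric obstruction to being a Jacobian, found by Buser and Sarnak.

\begin{thm}[\cite{BS94}]\label{thm:BS}
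Every compact Riemann surface of genus $g\geq2$ carries a nonzero harmonic $1$-form $\omega$ with integral periods such that
\[
\|\omega\|^2\leq\frac3\pi\log(4g+3).
\]
The order of growth $\log g$ cannot be improved.
\end{thm}

Their proof places a test form in the collar of a short closed geodesic. For two reasons, Theorem \ref{thm:BS} does not suffice for our problem. Abelian varieties with real multiplication have arbitrarily short periods near the cusps of their moduli space. Moreover, a fixed ring may act in arbitrarily large genus, where the bound $\log g$ is useless.

We say that a polarised abelian variety $A$ has \emph{real multiplication} by an order $\Ocal$ of a totally real field if there is a unital embedding $\Ocal\to\End(A)$ whose image is fixed pointwise by the Rosati involution. We impose no condition on $\dim A$. Our main results are as follows.

\begin{thm}\label{thm:main}
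There is an absolute constant $c>0$ with the following property. Let $A\neq0$ be the Jacobian of a smooth projective complex curve, or a product of such Jacobians, with its canonical polarisation. Let $\Ocal\subseteq\End(A)$ be a unital subring, stable under the Rosati involution, such that $\Ocal\otimes\Q$ is a division algebra of dimension $n$. Then the root discriminant of $\Ocal$ satisfies
\[
\delta(\Ocal)\geq c\sqrt n.
\]
\end{thm}

This applies to every order by which a Jacobian has real multiplication, and to the full endomorphism ring of every simple Jacobian.

\begin{cor}\label{cor:main}
There is a totally real field $F$, of degree $n$ say, such that no complex Jacobian of any genus has real multiplication by $\Ocal_F$. Moreover:
\begin{enumerate}
\item for no number field $E\supseteq F$ is $\Ocal_E$ the endomorphism ring of a Jacobian, or the centre of that ring;
\item for every multiple $g$ of $n$, the principally polarised abelian varieties with real multiplication by $\Ocal_F$ form a locus of dimension $g(g+n)/2n$ in $\mathcal A_g$ which is disjoint from the closure of the locus of Jacobians.
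\end{enumerate}
In particular, the Hilbert modular variety of $\Ocal_E$ contains no Jacobian for any totally real field $E\supseteq F$.
\end{cor}

The main new ingredient is a substitute for Theorem \ref{thm:BS} in which the genus does not appear. A simple closed curve $y$ has a dual harmonic form $\omega_y$, and the family of loops having nonzero intersection number with $y$ has a conformal modulus $M(y)$; see Definition \ref{def:M}. One always has $M(y)\leq\|\omega_y\|^2$. We prove that this can be reversed for a well chosen curve.

\begin{thm}\label{thm:geom}
There is an absolute constant $\kappa>0$ such that every compact Riemann surface of genus $g\geq1$ contains a non-separating simple closed curve $y$ with
\[
M(y)\geq\kappa\,\|\omega_y\|^2.
\]
\end{thm}

The ring $\Ocal$ turns $\omega_y$ into a vector-valued form with the same energy and with periods in the inverse different. When the discriminant is small, the nonzero elements of the inverse different are long, and this forces $M(y)$ to be small. The length estimate is a classical use of the arithmetic-geometric mean inequality. It is applied to class field towers in \cite{LT87}, and to the Riemann forms of CM abelian varieties in \cite[Lem.~3.6]{HP17} and \cite[Sec.~3]{FLL23}. Theorem \ref{thm:main} may also be compared with Dobrowolski's discriminant bound for the eigenvalues of integer symmetric matrices \cite{Dob08}.

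Our results concern rings, and not algebras. An order of large conductor in $F$ has a large discriminant, so we do not exclude that the field $F$ is the endomorphism algebra of a Jacobian. The proof is analytic, and we make no claim in positive characteristic.

The text is organised in the following way. Section \ref{sec:setup} contains the notation and the standard facts that we need. Section \ref{sec:short} treats surfaces with a short non-separating geodesic. For the remaining surfaces, we construct in Section \ref{sec:region} a region that is hard to cut in two, we find in Section \ref{sec:geodesic} a geodesic with a wide collar deep inside it, and we bound the modulus of this geodesic in Section \ref{sec:modulus}. The theorems are proved in Section \ref{sec:main}. Lastly, in Section \ref{sec:example} we apply them to a specific class field tower and obtain Corollary \ref{cor:main}.

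\section{Set-up}\label{sec:setup}

The following notation is in force throughout.

\begin{itemize}
\item $X$ is a compact connected Riemann surface of genus $g\geq1$. It carries a flat metric if $g=1$ and its metric of curvature $-1$ if $g\geq2$.
\item $|S|$ is the area of a Borel set $S$, and $\inj(p)$ is the injectivity radius at $p$. The function $\inj$ is $1$-Lipschitz. Paths and loops are piecewise smooth.
\item $\|\omega\|^2=\int_X|\omega|^2$ is the energy of a real $1$-form. A harmonic form has the least energy among the closed $L^2$ forms in its cohomology class.
\item For an oriented simple closed curve $y$, the harmonic form $\omega_y$ is defined by $\int_\gamma\omega_y=\gamma\cdot y$ for all loops $\gamma$.
\item For $g\geq2$, $\sigma(X)$ is the least length of a loop that is nonzero in $H_1(X,\Z)$. It is attained by a non-separating simple closed geodesic.
\item $K=10^6$.
\end{itemize}

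\begin{defi}[Modulus of a curve]\label{def:M}
For a continuous function $\rho\colon X\to[0,\infty)$, let $\ell_\rho(\gamma)=\int_\gamma\rho$ be the $\rho$-length of a path, and let $d_\rho$ be the associated pseudo-distance. We call $\rho$ \emph{admissible} for $y$ if $\ell_\rho(\gamma)\geq1$ for every loop $\gamma$ with $\gamma\cdot y\neq0$. We put
\[
M(y)=\inf\Big\{\int_X\rho^2 : \rho\text{ admissible for }y\Big\}.
\]
\end{defi}

If $y$ separates $X$, then $\rho=0$ is admissible and $M(y)=0$. For any nonempty set $S$, the function $u=d_\rho(\cdot,S)$ is Lipschitz and $|du|\leq\rho$ almost everywhere.

An annulus has \emph{modulus} $m$ if it is conformal to $(0,m)\times\R/\Z$. If $y$ is the core of such an annulus in $X$, with first coordinate $x$, then the form $dx/m$, extended by zero, is cohomologous to $\pm\omega_y$. As in \cite{BS94}, this gives
\begin{equation}\label{eq:annulus}
\|\omega_y\|^2\leq1/m.
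\end{equation}

\begin{defi}[Root discriminant]
Let $\Ocal$ be an order in a division algebra $D$ of dimension $n$ over $\Q$, and let $\Tr(\alpha)$ be the trace of left multiplication by $\alpha$ on $D$. We put
\[
\Ocal^\vee=\{\beta\in D:\Tr(\beta\Ocal)\subseteq\Z\},\qquad \delta(\Ocal)=[\Ocal^\vee:\Ocal]^{1/n}.
\]
For a ring of integers, these are the usual inverse different and root discriminant.
\end{defi}

\subsection{Hyperbolic surfaces}

Let $g\geq2$. Our reference is \cite{Bus92}. Every deck transformation $\varphi\neq1$ of the universal cover $\HH\to X$ has an axis and a translation length $\tau>0$. If $q$ lies at distance $\eta$ from the axis, then
\begin{equation}\label{eq:displ}
\sinh\big(d(q,\varphi q)/2\big)=\sinh(\tau/2)\cosh\eta.
\end{equation}
Each side of a geodesic triangle in $\HH$ lies within distance $1$ of the union of the other two. In Fermi coordinates $(s,t)$ along a geodesic, the metric is $\cosh^2t\,ds^2+dt^2$.

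By the collar theorem \cite[Thm.~4.1.1]{Bus92}, a simple closed geodesic of length $\ell$ has an embedded collar $|t|<w$ with $\sinh w\sinh(\ell/2)=1$. A collar $|t|<w$ has modulus
\begin{equation}\label{eq:collar}
\frac1\ell\int_{-w}^w\frac{dt}{\cosh t}.
\end{equation}
By Bers' theorem \cite[Thm.~5.1.2]{Bus92}, $X$ has a pants decomposition by geodesics of length at most $26(g-1)$. One of them is non-separating, so
\begin{equation}\label{eq:bers}
\sigma(X)\leq26(g-1).
\end{equation}

\subsection{Sets of finite perimeter}

We write $P(S)$ for the perimeter of $S\subseteq X$, and $P(S;U)$ for its perimeter relative to a Borel set $U$. The set of points where $S$ has density $1$ is denoted by $S^{(1)}$. We use three standard facts. They are proved in \cite[Ch.~13 and Thm.~16.3]{Mag12} in the Euclidean case, and they carry over to $X$ by using charts.

\begin{itemize}
\item[(P1)] If $P(S)<\infty$, there are smooth functions $f_j\to1_S$ in $L^1$ with $\int_X|df_j|\to P(S)$.
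\item[(P2)] If $u$ is Lipschitz, $U$ is a Borel set and $J$ is an open interval, then
\[
\int_JP(\{u>s\};U)\,ds=\int_{U\cap u^{-1}(J)}|du|.
\]
\item[(P3)] If $S$ and $S'$ have finite perimeter, then
\[
P(S\cap S')+P(S\setminus S')\leq P(S)+2P(S';S^{(1)}).
\]
\end{itemize}

\section{Bounds on the modulus when there is a short loop}\label{sec:short}

We begin with the easy case of Theorem \ref{thm:geom}.

\begin{prop}\label{prop:short}
If the non-separating curve $y$ is the core of an annulus of modulus $m$, then
\[
M(y)\geq\tfrac14\min\{1,m^2\}\,\|\omega_y\|^2.
\]
\end{prop}

\begin{proof}
Let $\rho$ be admissible and put $\mathcal E=\int_X\rho^2$. If $\mathcal E\geq m/4$, then $\mathcal E\geq m^2\|\omega_y\|^2/4$ by \eqref{eq:annulus}. So assume that $\mathcal E<m/4$.

The circles $y_x=\{x\}\times\R/\Z$ satisfy $\int_0^m\ell_\rho(y_x)^2dx\leq\mathcal E$, by conformal invariance and the Cauchy--Schwarz inequality. Hence one of them has $\rho$-length less than $1/2$. Cutting $X$ along it gives a connected surface with two boundary circles $y_-$ and $y_+$. Any path from $y_-$ to $y_+$ can be closed up by an arc of $y_x$ into a loop whose intersection number with $y$ is $\pm1$. So such a path has $\rho$-length at least $1/2$.

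The function $u=\min\{1,2d_\rho(\cdot,y_-)\}$ on the cut surface is therefore $0$ on $y_-$ and $1$ on $y_+$. It defines a Lipschitz map $X\to\R/\Z$ whose differential is cohomologous to $\pm\omega_y$. Thus $\|\omega_y\|^2\leq\|du\|^2\leq4\mathcal E$.
\end{proof}

\begin{cor}\label{cor:short}
For every $K_1>0$, the conclusion of Theorem \ref{thm:geom} holds, with $\kappa$ depending only on $K_1$, for all $X$ such that $g=1$ or $\sigma(X)\leq K_1$.
\end{cor}

\begin{proof}
A torus contains a non-separating annulus of modulus at least $\sqrt3/2$. If $\sigma(X)\leq K_1$, the collar of a shortest non-separating geodesic has modulus bounded below in terms of $K_1$, by \eqref{eq:collar}.
\end{proof}

\section{Isoperimetric bounds on a thick region}\label{sec:region}

From here until the end of Section \ref{sec:modulus} we assume $g\geq2$. The surface $X$ may have narrow necks at many different scales. The aim of this section is to pass to a region that has none.

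\begin{prop}\label{prop:region}
There is an absolute constant $K_1$ such that, if $\sigma(X)>K_1$, then $X$ contains a Borel set $\Omega$ of area $N\geq e^{400}$ with the following properties.
\begin{itemize}
\item[$(a)$] We have $\inj\geq K$ on $\Omega$.
\item[$(b)$] We have $P(\Omega)\leq N^{3/4}$.
\item[$(c)$] Let $u\colon X\to[0,1]$ be Lipschitz and let $a\geq e^{500}$. If both $\Omega\cap\{u=0\}$ and $\Omega\cap\{u=1\}$ have area at least $a$, then $\|du\|\geq a^{1/4}/300$.
\end{itemize}
\end{prop}

We call a Borel set $S\subseteq\{\inj\geq K\}$ \emph{good} if
\begin{equation}\label{eq:good}
P(S)+e^{300}\leq|S|^{3/4}.
\end{equation}
We will take for $\Omega$ a good set of almost minimal area. This is a continuous version of the way expanding subgraphs are extracted in graph theory, as in \cite{KS96}. The passage from an isoperimetric inequality to $(c)$ follows Maz'ya \cite{Maz11}. We first need one good set.

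\begin{lem}\label{lem:good}
If $K_1$ is large enough and $\sigma(X)>K_1$, then a good set exists.
\end{lem}

\begin{proof}
Take $K_1\geq2K$. If $X$ has no closed geodesic of length at most $2K$, then $X$ itself is good for $K_1$ large, since $P(X)=0$ and $|X|=4\pi(g-1)$ is large by \eqref{eq:bers}.

Otherwise $X$ has simple closed geodesics of length at most $2K$, and all of them separate. Among the compact subsurfaces bounded by a single such geodesic, choose one, $Z$, of least genus $h$. Then $\partial Z$ is the only such geodesic in $Z$, because another one would bound a subsurface of $Z$ of smaller area, hence of smaller genus.

We claim that $h$ is large. The double of $Z$ has genus $2h$, so by \eqref{eq:bers} it contains a non-separating simple closed geodesic $\gamma$ of length at most $52h$. If $\gamma$ meets $\partial Z$, cut it at the intersection points and close each piece by an arc of $\partial Z$. As $\partial Z$ is null-homologous, one of the resulting loops is nonzero in homology. After a reflection if necessary, we obtain in all cases a loop in $Z$, nonzero in $H_1(Z,\Z)$, of length at most $52h+2K$. Since $H_1(Z,\Z)$ injects into $H_1(X,\Z)$, we get
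\begin{equation}\label{eq:h}
52h+2K>K_1.
\end{equation}

Let $\ell\leq2K$ be the length of $\partial Z$, and define $w\geq K$ by $\sinh(\ell/2)\cosh(w-K)=\sinh K$. Let $p\in Z$ be at distance more than $w$ from $\partial Z$, and suppose that $\inj(p)<K$. A shortest non-contractible loop at $p$ is simple and has length less than $2K$, so it lies in $Z$. It is freely homotopic to a simple closed geodesic in $Z$ of length less than $2K$, which must be $\partial Z$. Then \eqref{eq:displ} shows that the loop has length at least $2K$, a contradiction. Hence $\inj(p)\geq K$.

The points of $Z$ within distance $w+1$ of $\partial Z$ form a set of area at most
\[
\ell\sinh(w+1)\leq2\sinh(\ell/2)\,e^{K+1}\cosh(w-K)\leq e^{2K+1}.
\]
By (P2), there is $w'\in(w,w+1)$ such that $S=\{p\in Z:d(p,\partial Z)>w'\}$ has perimeter at most $e^{2K+1}$. Also $|S|\geq2\pi(2h-1)-e^{2K+1}$. By \eqref{eq:h}, the set $S$ is good once $K_1$ is large enough.
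\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:region}]
Let $N_0$ be the infimum of the areas of good sets, and let $\Omega$ be a good set of area $N<N_0+1$. Then $N\geq e^{400}$, and $(a)$ and $(b)$ hold.

Let $u$ and $a$ be as in $(c)$, and put $V(s)=|\Omega\cap\{u>s\}|$. Replacing $u$ by $1-u$ if necessary, we may assume that $V(1/2)\leq N/2$. So $a\leq V(s)\leq N/2$ for $s\in[1/2,1)$. For such $s$, the sets $\Omega\cap\{u>s\}$ and $\Omega\setminus\{u>s\}$ have area at most $N-1<N_0$, so both violate \eqref{eq:good}. Write $V=V(s)$ and $b(s)=P(\{u>s\};\Omega^{(1)})$. By (P3), for almost all these $s$,
\[
V^{3/4}+(N-V)^{3/4}-2e^{300}\leq P(\Omega)+2b(s)\leq N^{3/4}-e^{300}+2b(s).
\]
By concavity, $N^{3/4}-(N-V)^{3/4}\leq\frac34V(N-V)^{-1/4}\leq\frac34V^{3/4}$. As $V^{3/4}\geq8e^{300}$, we obtain
\[
b(s)\geq V(s)^{3/4}/16.
\]

For $j\geq0$, the $s\in[1/2,1)$ with $2^ja\leq V(s)<2^{j+1}a$ form an interval. Let $J_j$ be its interior and $\lambda_j$ its length. The set $\Omega\cap u^{-1}(J_j)$ has area at most $2^{j+1}a$. So (P2) and the Cauchy--Schwarz inequality give
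\[
\lambda_j\,(2^ja)^{3/4}/16\leq(2^{j+1}a)^{1/2}\,\|du\|.
\]
Summing over $j$, we find
\[
\frac12=\sum_{j\geq0}\lambda_j\leq\frac{16\sqrt2}{1-2^{-1/4}}\,a^{-1/4}\|du\|\leq150\,a^{-1/4}\|du\|.\qedhere
\]
\end{proof}

\section{A closed geodesic deep inside the region}\label{sec:geodesic}

We assume $\sigma(X)>K_1$ and fix $\Omega$ and $N$ as in Proposition \ref{prop:region}. Let $\widetilde\Omega\subseteq\HH$ be the preimage of $\Omega$, and let $B(q,t)\subseteq\HH$ be the disc of centre $q$ and radius $t$.

\begin{defi}[Deep points]
A point $p\in X$ with lift $\tilde p$ is \emph{$t$-deep} if $|B(\tilde p,t)\setminus\widetilde\Omega|\leq1$. A closed geodesic of length $L$ is \emph{deep} if $L\geq K$ and all its points are $L/30$-deep.
\end{defi}

The purpose of this section is to prove the following statement.

\begin{prop}\label{prop:geodesic}
There is a deep simple closed geodesic, of length $L$ say, whose collar $|t|\leq L/1000$ is embedded in $X$.
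\end{prop}

Let $\mu$ be the Liouville measure on the unit tangent bundle, normalised so that its projection to $X$ is the area. Let $p_s(v)$ be the point reached at time $s$ by the geodesic with initial vector $v$. The geodesic flow preserves $\mu$. So $\int|f(p_s(v))-f(p_0(v))|\,d\mu\leq s\int_X|df|$ for smooth $f$, and (P1) gives
\begin{equation}\label{eq:flow}
\mu\{v:p_0(v)\in\Omega,\ p_s(v)\notin\Omega\}\leq sN^{3/4}.
\end{equation}

We record three properties of deep points.
\begin{itemize}
\item[(D1)] If $p$ is $t$-deep and $d(p,p')\leq s\leq t$, then $p'$ is $(t-s)$-deep.
\item[(D2)] If $p$ is $1$-deep, then $\inj(p)\geq K-1$.
\item[(D3)] The $1$-deep points form a set of area at most $2N$.
\end{itemize}
The first is an inclusion of discs. For the other two, note that a disc of radius $1$ has area $v_1=2\pi(\cosh1-1)>3$. If $p$ is $1$-deep, then $|B(\tilde p,1)\cap\widetilde\Omega|\geq v_1-1>0$, which gives (D2). The integral of $|B(\tilde p,1)\cap\widetilde\Omega|$ over $X$ equals $v_1N$ by the invariance of $\mu$, which gives (D3).

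\subsection{Closing a broken geodesic}

\begin{lem}\label{lem:closing}
Let $\varphi\neq1$ be a deck transformation. Suppose that a point $q\in\HH$ is joined to $\varphi q$ by a path of length at most $\lambda$, made of at most two geodesic segments, whose projection consists of $t$-deep points, with $t\geq6$. Then $X$ has a closed geodesic of length between $K$ and $\lambda$ all of whose points are $(t-5)$-deep.
\end{lem}

\begin{proof}
Let $\tau\leq\lambda$ be the translation length of $\varphi$, and let $z$ be the foot of $q$ on the axis. The segment $[q,\varphi q]$ lies within distance $1$ of the given path, so it projects to $(t-1)$-deep points.

We first show that $\tau>4$. Let $q'$ be the midpoint of $[q,\varphi q]$ and $\eta$ its distance from the axis. If $\eta>0$, the perpendicular from $q'$ to the axis cuts the quadrilateral with vertices $q,z,\varphi z,\varphi q$ into two quadrilaterals with three right angles. The cosine of their fourth angle is $\sinh(\tau/2)\sinh\eta$ \cite[Thm.~2.3.1]{Bus92}. So $\sinh(\tau/2)\sinh\eta<1$ in all cases. By (D2) and \eqref{eq:displ},
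\[
\sinh(K-1)\leq\sinh\big(d(q',\varphi q')/2\big)=\sinh(\tau/2)\cosh\eta<\cosh(\tau/2).
\]
Hence $\tau>4$.

Each point of $[z,\varphi z]$ is within distance $2$ of one of the other three sides of the quadrilateral. If it is at distance more than $2$ from $z$ and $\varphi z$, that side must be $[q,\varphi q]$, since the other two are perpendicular to the axis. As $\tau>4$, the whole of $[z,\varphi z]$ is thus within distance $4$ of $[q,\varphi q]$. It projects to a closed geodesic of length $\tau$ with $(t-5)$-deep points, and $\tau\geq2(K-1)\geq K$ by (D2).
\end{proof}

\subsection{From a deep geodesic to a wide collar}

\begin{lem}\label{lem:exists}
There is a deep closed geodesic.
\end{lem}

\begin{proof}
Put $t=\frac18\log N$ and $T=\lceil\log N\rceil+1$. In polar coordinates, \eqref{eq:flow} gives
\[
\int_\Omega|B(\tilde p,t)\setminus\widetilde\Omega|\,dp\leq N^{3/4}\int_0^t2\pi s\sinh s\,ds\leq\pi te^tN^{3/4}\leq N^{7/8}\log N.
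\]
So the points of $\Omega$ that are not $t$-deep have area at most $N^{7/8}\log N$.

Call a unit vector $v$ based in $\Omega$ \emph{bad} if $p_j(v)$ fails to be a $t$-deep point of $\Omega$ for some integer $0\leq j\leq T$. By \eqref{eq:flow} and the invariance of $\mu$, the bad vectors have measure at most
\[
(T+1)\big(TN^{3/4}+N^{7/8}\log N\big)<N/2,
\]
because $N\geq e^{400}$. Hence at some $p\in\Omega$ at least half of the directions are not bad. Let $\Sigma\subseteq\HH$ be the union of the segments of length $T$ that leave $\tilde p$ in these directions. It projects to $(t-1)$-deep points, and
\[
|\Sigma|\geq\pi(\cosh T-1)>2N.
\]
By (D3), the projection is not injective on $\Sigma$. So $\Sigma$ contains two points $q$ and $\varphi q$ with $\varphi\neq1$. Lemma \ref{lem:closing}, applied to the path from $q$ to $\varphi q$ through $\tilde p$, gives a closed geodesic of length $L$ with $K\leq L\leq2T\leq3\log N$, whose points are $(t-6)$-deep. Finally, $t-6\geq\frac1{10}\log N\geq L/30$.
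\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geodesic}]
Let $y$ be a shortest deep closed geodesic, let $L$ be its length, and put $r=L/1000$. By (D2), the primitive geodesic underlying $y$ has length at least $K$, so it is deep too. Hence $y$ is primitive. Let $\tilde y\subseteq\HH$ be a lift of $y$, and let $\varphi_0$ generate its stabiliser.

Suppose that the $r$-neighbourhood of $\tilde y$, taken modulo $\varphi_0$, does not embed in $X$. Then there are a deck transformation $\varphi\notin\langle\varphi_0\rangle$ and points $z,z'\in\tilde y$ with $d(z',\varphi z)\leq2r$. Replacing $(\varphi,z)$ by $(\varphi\varphi_0^{-k},\varphi_0^kz)$, we may assume that $d(z,z')\leq L/2$. The path from $z$ to $\varphi z$ through $z'$ has length at most $0.502L$. It stays within distance $r$ of $\tilde y\cup\varphi\tilde y$, so it projects to $(L/30-r)$-deep points.

Lemma \ref{lem:closing} now gives a closed geodesic of length $L'$, with $K\leq L'\leq0.502L$, whose points are $(L/30-r-5)$-deep. Since $L\geq K$, we have $L/30-r-5\geq L'/30$. So this geodesic is deep and shorter than $y$, which is a contradiction. Therefore the collar is embedded, and in particular $y$ is simple.
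\end{proof}

\section{A lower bound for the modulus of the deep geodesic}\label{sec:modulus}

We keep the assumptions of Section \ref{sec:geodesic}. We show that an admissible function of small energy would cut $\Omega$ into two large pieces too cheaply.

\begin{prop}\label{prop:modulus}
The geodesic $y$ of Proposition \ref{prop:geodesic} satisfies $M(y)\geq L/200$ and $\|\omega_y\|^2\leq L$. In particular, it is non-separating.
\end{prop}

\begin{proof}
Put $r=L/1000\geq1000$, and use the Fermi coordinates $(s,t)\in\R/L\Z\times[-r,r]$ on the collar. By \eqref{eq:collar} the collar has modulus at least $1/L$, so $\|\omega_y\|^2\leq L$ by \eqref{eq:annulus}.

Suppose that $\rho$ is admissible for $y$ and $\int_X\rho^2\leq L/200$. By averaging, there is a closed arc $I\subseteq\R/L\Z$ of length $1$ such that
\[
\int_I\int_{-r}^r\rho^2\cosh t\,dt\,ds\leq\frac1{200}.
\]
As $\int_\R dt/\cosh t=\pi$, the Cauchy--Schwarz inequality gives
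\[
\int_I\ell_\rho\big(\{s\}\times[-r,r]\big)^2ds\leq\frac\pi{200},\qquad
\int_0^1\ell_\rho\big(I\times\{t\}\big)^2dt\leq\frac{\cosh1}{200}.
\]
So the closed set $I'$ of those $s\in I$ with $\ell_\rho(\{s\}\times[-r,r])\leq1/5$ has measure at least $1/2$. Also $\ell_\rho(I\times\{t_0\})\leq1/10$ for some $t_0\in(0,1)$. Put
\[
Q_-=I'\times[-r,1-r],\qquad Q_+=I'\times[r-1,r].
\]
Any point of $Q_+$ can be joined to any point of $Q_-$ by two segments with $s$ constant and one arc of $I\times\{t_0\}$. This path crosses $y$ exactly once and has $\rho$-length at most $1/2$. Since $\rho$ is admissible, every path from $Q_-$ to $Q_+$ that avoids $y$ has $\rho$-length at least $1/2$.

Let $\chi=\max\{0,1-|t|\}$ on the collar and $\chi=0$ elsewhere, so that $\int_X\chi^2\leq2L$. Every path that starts in $Q_-$ and meets $y$ has $\chi$-length at least $1/2$. Hence the Lipschitz function
\[
u=\min\{1,\,2d_{\rho+\chi}(\cdot,Q_-)\}
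\]
on $X$ equals $0$ on $Q_-$ and $1$ on $Q_+$. Its energy satisfies
\begin{equation}\label{eq:upper}
\|du\|^2\leq8\int_X(\rho^2+\chi^2)\leq20L.
\end{equation}

On the other hand, $|Q_\pm|\geq\frac12\cosh(r-1)\geq e^r/11$. The rectangle $I\times[-r,r]$ lifts into a disc of radius $r+1\leq L/30$ centred on a lift of $y$. As $y$ is deep, it follows that $|Q_\pm\setminus\Omega|\leq1$. So $|Q_\pm\cap\Omega|\geq e^r/20\geq e^{500}$, and Proposition \ref{prop:region}$(c)$ gives
\[
\|du\|^2\geq\frac{e^{L/2000}}{300^2\sqrt{20}}.
\]
For $L\geq10^6$ this contradicts \eqref{eq:upper}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Let $K_1$ be the absolute constant of Proposition \ref{prop:region}. If $g=1$ or $\sigma(X)\leq K_1$, we apply Corollary \ref{cor:short}. Otherwise Proposition \ref{prop:modulus} gives a non-separating $y$ with $M(y)\geq\|\omega_y\|^2/200$.
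\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $A=\Jac(X_1)\times\dots\times\Jac(X_k)$, with all $X_i$ of positive genus. We identify $H^1(A,\R)$ with the space of harmonic forms on the disjoint union of the $X_i$, equipped with the energy norm. Then $H^1(A,\Z)$ consists of the forms with integral periods.

Put $D=\Ocal\otimes\Q$ and $D_\R=\Ocal\otimes\R$, and let $\dagger$ be the Rosati involution. An element $\alpha\in D_\R$ acts on $H^1(A,\R)$ by pull-back. The adjoint of $\alpha^*$ is $(\alpha^\dagger)^*$, because $\dagger$ is the adjoint for the intersection form and endomorphisms commute with the Hodge star. As $H^1(A,\Q)$ is a free $D$-module, the trace of $\alpha^*$ is a fixed positive multiple of $\Tr(\alpha)$. Hence $\langle\alpha,\beta\rangle=\Tr(\alpha\beta^\dagger)$ is a scalar product on $D_\R$. Let $e_1,\dots,e_n$ be an orthonormal basis. For all $\alpha\in D_\R$ we have
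\[
\Tr\Big(\alpha\sum_je_je_j^\dagger\Big)=\sum_j\langle\alpha e_j,e_j\rangle=\Tr(\alpha),
\]
and therefore $\sum_je_je_j^\dagger=1$.

Let $y\subseteq X_1$ be the curve given by Theorem \ref{thm:geom}. Extend $\omega=\omega_y\neq0$ by zero to the other $X_i$, and define on $X_1$ the continuous function
\[
\rho=\Big(\sum_j|e_j^*\omega|^2\Big)^{1/2}.
\]
Since $\sum_je_je_j^\dagger=1$, we have
\begin{equation}\label{eq:energy}
\int_{X_1}\rho^2\leq\sum_j\|e_j^*\omega\|^2=\|\omega\|^2.
\end{equation}

Let $\gamma$ be a loop in $X_1$ with $\gamma\cdot y\neq0$. There is a unique $\beta\in D_\R$ such that
\[
\Tr(\beta\alpha)=\int_\gamma\alpha^*\omega\qquad\text{for all }\alpha\in D_\R.
\]
The right-hand side is an integer for $\alpha\in\Ocal$, and it is nonzero for $\alpha=1$. So $\beta$ is a nonzero element of $\Ocal^\vee$. As $D$ is a division algebra, $\beta\Ocal$ is a sublattice of finite index in $\Ocal^\vee$. Comparing covolumes, we see that left multiplication $m_\beta$ by $\beta$ satisfies $|\det m_\beta|\geq\delta(\Ocal)^{-n}$. The adjoint of $m_\beta$ is $m_{\beta^\dagger}$. So the arithmetic-geometric mean inequality, applied to the eigenvalues of $m_{\beta^\dagger}m_\beta$, gives
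\[
\Tr(\beta^\dagger\beta)\geq n\,|\det m_\beta|^{2/n}\geq n/\delta(\Ocal)^2.
\]
By the triangle inequality in $\R^n$,
\[
\ell_\rho(\gamma)^2\geq\sum_j\Big(\int_\gamma e_j^*\omega\Big)^2=\sum_j\langle e_j,\beta^\dagger\rangle^2=\Tr(\beta^\dagger\beta)\geq\frac n{\delta(\Ocal)^2}.
\]
Thus $\delta(\Ocal)\rho/\sqrt n$ is admissible for $y$. Together with \eqref{eq:energy}, this yields
\[
\kappa\,\|\omega\|^2\leq M(y)\leq\frac{\delta(\Ocal)^2}n\,\|\omega\|^2,
\]
and the theorem holds with $c=\sqrt\kappa$.
\end{proof}

\begin{rem}
The exponent $1/2$ in Theorem \ref{thm:main} cannot be replaced by a number larger than $1$. Indeed, for an odd prime $p$, the Jacobian of $y^2=x^p-1$ has real multiplication by $\Z[\zeta_p+\zeta_p^{-1}]$. This ring has rank $n=(p-1)/2$ and root discriminant less than $2n+1$.
\end{rem}

\begin{question}
Does Theorem \ref{thm:main} hold with $cn$ in place of $c\sqrt n$?
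\end{question}

\section{An example: the class field tower of $\Q(\sqrt{9699690})$}\label{sec:example}

We now exhibit fields that violate the inequality of Theorem \ref{thm:main}, and so prove Corollary \ref{cor:main}.

\subsection{The fields}

Let $F_0=\Q(\sqrt{2\cdot3\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19})$. Its root discriminant is less than $6229$. Eight primes ramify in $F_0$, so by genus theory its class group has $2$-rank at least $6$. By the theorem of Golod and Shafarevich \cite{GS64}, in the form given in \cite{Roq67}, a real quadratic field with this property has an infinite pro-$2$ extension unramified at all places, including the real ones.

Hence for every $k$ there is a totally real field $F_k\supseteq F_0$ of degree $2^{k+1}$ over $\Q$ with $\delta(\Ocal_{F_k})<6229$. Fix any $k$ with $c^22^{k+1}>6229^2$, and put $F=F_k$ and $n=2^{k+1}$.

\subsection{The excluded rings}

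\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}, no Jacobian and no product of Jacobians has real multiplication by $\Ocal_F$.

Suppose that the centre of $\End(\Jac(X))$ is $\Ocal_E$ for a number field $E\supseteq F$. The Rosati involution induces a positive involution of $E$. So either $E$ is totally real and the involution is trivial, or $E$ is a CM field and the involution is complex conjugation. In both cases $\Ocal_F$ is fixed pointwise, which is impossible. This proves (1).

Let $g=nm$. The module $(\Ocal_F\oplus\Ocal_F^\vee)^m$ carries a unimodular symplectic form given by the trace. So the locus in (2) is nonempty, and its components are uniformised by the product of $n$ Siegel spaces of degree $m$ \cite{Shi63}. Its dimension is $nm(m+1)/2=g(g+n)/2n$. The closure of the locus of Jacobians in $\mathcal A_g$ consists of products of Jacobians with their canonical polarisations, so the two loci are disjoint. The last assertion follows because real multiplication by $\Ocal_E$ restricts to real multiplication by $\Ocal_F$.
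\end{proof}

\begin{rem}
The constant $c$ is effective, but our proof gives an extremely small value, so the degree of $F$ is extremely large. We do not know the least degree of a totally real field whose ring of integers acts by real multiplication on no Jacobian.
\end{rem}

\end{document}
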